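\documentclass[11pt,reqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Large-dimensional Central Limit Theorem on Rectangles with Near-optimal Error Bounds for Arbitrary Covariance}
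\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We bound the error of the Gaussian approximation on rectangles for a sum of $n$ independent random vectors in $\R^d$, with no assumption on the correlation matrix. For bounded summands the error is at most of order $\eta\log(1/\eta)$, where $\eta=(\log^3 d/n)^{1/2}$. Thus the rate $n^{-1/2}$, up to logarithms, and the optimal growth condition $\log^3d=o(n)$ both hold for singular covariance matrices, and hence on convex polytopes. We give a corresponding bound under moments of any order $q>2$ and show that it is optimal up to one logarithmic factor. We also obtain a sharp bound for the expected maximum and the near $n^{-1/2}$ accuracy of the Gaussian wild bootstrap. The proofs combine Stein's method with log-concavity.

\section{Introduction}

Consider a sum $W=\sum_{i=1}^n\xi_i$ of independent centered random vectors in $\R^d$, and let $Z\sim N(0,\Sigma)$ with $\Sigma=\Var(W)$. The basic problem of large-dimensional Gaussian approximation, as formulated by \citet{FK24}, is to find the best bound on $|\P(W\in A)-\P(Z\in A)|$ in terms of $n$ and $d$, and in particular the fastest admissible growth of $d$. They treated convex sets and Euclidean balls. For these classes, sharp results are now available; see \citet{Li26}, \citet{Zh26a,Zh26b} and \citet{NSSU26}.

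This paper concerns the third standard class, the class $\mathcal R$ of rectangles, that is, products of $d$ intervals. It is the class used in simultaneous inference, and the one for which $d$ may be far larger than $n$. Put
\[
\rho_{\mathcal R}=\sup_{A\in\mathcal R}|\P(W\in A)-\P(Z\in A)|.
\]
To describe earlier work, suppose that $\Sigma$ has unit diagonal and $|\xi_{ij}|\le B/\sqrt n$ for a fixed $B$. After the initial result of \citet{CCK13}, the bound $(\log^7(dn)/n)^{1/6}$ was proved by \citet{CCK17} and the bound $(\log^5(dn)/n)^{1/4}$ by \citet{CCKK22}. These hold for every $\Sigma$. If the smallest eigenvalue of $\Sigma$ is bounded away from zero, more is known. Following \citet{FK21}, \citet{Lo22} and \citet{KR20}, \citet{CCK23} proved in that case that
\begin{equation}\label{eq:cck}
\rho_{\mathcal R}=O\Big(\sqrt{\frac{\log^3d}{n}}\,\log n\Big);
\end{equation}
see also \citet{AL26} on the optimal rate. The order $(\log^3d/n)^{1/2}$ cannot be improved, even for independent coordinates \citep[Proposition 1.1]{FK21}.

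The eigenvalue condition excludes many of the intended applications, such as all pairwise comparisons, suprema of empirical processes over fine nets, and polytopes with more facets than the dimension. Rates close to $n^{-1/2}$ have been obtained without it when all $3\times3$ principal submatrices of $\Sigma$ are uniformly nondegenerate \citep{FKLZ23} and when the summands are log-concave \citep{FK24b}. For unrestricted $\Sigma$, the best rate we are aware of is $n^{-1/3}$ up to logarithms, announced by \citet{GZ26}.\footnote{We have not checked the details of \citet{AL26} or \citet{GZ26}, and we use no result from either.}

We show that no condition on $\Sigma$ is needed. In the above setting, our main result (cf.\ Theorem \ref{thm:main}) reads
\begin{equation}\label{eq:intro}
\rho_{\mathcal R}\le C\eta\,(|\log\eta|\vee1),\qquad \eta=B\sqrt{\frac{\log^3(ed)}{n}},
\end{equation}
with an absolute constant $C$. This contains \eqref{eq:cck}, and it shows that the Gaussian approximation is valid for every $\Sigma$ as soon as $\log^3d=o(n)$. The theorem also covers summands with finitely many moments, and it is optimal up to the factor $|\log\eta|$ for each moment order (cf.\ Proposition \ref{prop:lower}). For the expected maximum we obtain the exact order (cf.\ Theorem \ref{thm:mean}). For the Gaussian wild bootstrap we improve the rate $n^{-1/4}$ of \citet{CCKK22} to $n^{-1/2}$, up to logarithms (cf.\ Theorem \ref{thm:boot}).

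We use Stein's method in the interpolation form of \citet{CCK13}, together with the usual recursive inequality for the error. There are three further steps.

First, we choose a smoothed indicator whose first partial derivatives are log-concave. Its third derivative is then dominated by a positive semidefinite matrix $\cQ(w)$. The key observation is that $\cQ(w)$ changes by at most a constant factor when a summand is added to $w$. We deduce this from a variational formula for the Hessian of a log-concave marginal, of the kind found in \citet{HS94}, \citet{BBN03} and \citet{CFM04}. As a result, the error in Stein's identity involves only the trace of $\Sigma\cQ$.

Second, we bound that trace by using disjoint outer normal regions of the faces of a polytope. This idea is due to \citet{Na03} for facets and to \citet{FKLZ23} for faces of higher codimension. A matrix-weighted surface bound is also an ingredient of \citet{GZ26}.

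Third, near the non-Gaussian end of the interpolation we modify the test function by an entropy term that absorbs the main error. This step gives the exact growth condition on $d$.

Section \ref{sec:main} states the Gaussian approximation results, Section \ref{sec:boot} treats the bootstrap, and the proofs are in Section \ref{sec:proofs}.

Throughout, $C$ and $c$ are positive absolute constants whose values may change, and
\[
L=\log(ed),\qquad \Psi(x)=x(|\log x|\vee1).
\]
The function $\Psi$ is increasing, and $\Psi(Cx)\le C'\Psi(x)$ with $C'$ depending only on $C$. We write $|\cdot|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for the Euclidean, $\ell^1$ and maximum norms, $\max(w)=\max_jw_j$, and $\one=(1,\dots,1)^\top$. Inequalities between vectors are coordinatewise. For $t\in\R$, $w+t$ means $w+t\one$.

\section{Approximation on Rectangles}\label{sec:main}

Let $\xi_1,\dots,\xi_n$ be independent centered random vectors in $\R^d$ with finite second moments, and let $W$, $\Sigma$ and $Z$ be as above. Define
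\[
M_q=\Big(\sum_{i=1}^n\E\|\xi_i\|_\infty^q\Big)^{1/q}\quad(2\le q<\infty),\qquad
M_\infty=\max_i\operatorname*{ess\,sup}\|\xi_i\|_\infty .
\]
Since $\mathcal R$ is invariant under rescaling of the coordinates, the assumption on the diagonal in our main theorem is only a normalization.

\begin{theorem}\label{thm:main}
Suppose that $\Sigma_{jj}=1$ for all $j$. Then, for every $q\in[2,\infty]$,
\begin{equation}\label{eq:main}
\rho_{\mathcal R}\le C\,\Psi\big(L^{3/2-1/q}M_q\big).
\end{equation}
\end{theorem}

The argument of $\Psi$ in \eqref{eq:main} is of the right order.

\begin{proposition}\label{prop:lower}
Let $q\in(2,\infty]$, $d\ge4$ and $x\in(0,1]$. There exist $n$ and independent centered $\xi_1,\dots,\xi_n$ in $\R^d$ such that $\Sigma$ has unit diagonal, $L^{3/2-1/q}M_q\le x$ and $\rho_{\mathcal R}\ge cx$.
\end{proposition}

We do not know whether $\Psi(x)$ can be replaced by $x$ in \eqref{eq:main}. For normalized sums, the theorem takes the following form.

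\begin{corollary}\label{cor}
Let $\xi_i=X_i/\sqrt n$ and suppose that $\Sigma_{jj}\ge1$ for all $j$. Then $\rho_{\mathcal R}\le C\Psi(\eta)$, where
\[
\eta=\begin{cases}
BL^{3/2}n^{-1/2}&\text{if }|X_{ij}|\le B\text{ for all }i,j,\\
BL^{3/2}\log(edn)\,n^{-1/2}&\text{if }\E e^{|X_{ij}|/B}\le2\text{ for all }i,j,\\
BL^{3/2-1/q}n^{-1/2+1/q}&\text{if }q\ge2\text{ and }\E\|X_i\|_\infty^q\le B^q\text{ for all }i.
\end{cases}
\]
\end{corollary}

\begin{proof}
Dividing the $j$th coordinate by $\Sigma_{jj}^{1/2}$ preserves the assumptions. The first and third cases are then immediate. In the second, $\sum_i\E\|X_i\|_\infty^q\le2dn\,\Gamma(q+1)B^q$, so that $M_q\le CBq/\sqrt n$ for $q=2\log(edn)$.
\end{proof}

\begin{remark}
For $q=3$ and $q=4$, the third case gives $\eta=B(L^7/n)^{1/6}$ and $\eta=B(L^5/n)^{1/4}$. These are the orders in \citet{CCK17} and \citet{CCKK22}. In the latter bound the term of order $n^{-1/4}$ persists however many moments are assumed, whereas Corollary \ref{cor} keeps improving as $q$ grows.
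\end{remark}

\begin{remark}[Polytopes]
Let $V$ be a sum of independent centered vectors in a space of any dimension, and let $A=\{x:v_j\cdot x\le y_j,\ 1\le j\le d\}$. Since singular $\Sigma$ is allowed, Theorem \ref{thm:main} applies to the standardized vector $(v_j\cdot V)_{j\le d}$. It bounds the Gaussian approximation error for $\P(V\in A)$ with no dependence on the ambient dimension or on the angles between the facets.
\end{remark}

For the expected maximum there is no logarithmic loss, and the variances are unrestricted.

\begin{theorem}\label{thm:mean}
For every $\Sigma$ and every $y\in\R^d$,
\[
|\E\max(W-y)-\E\max(Z-y)|\le CLM_\infty .
\]
\end{theorem}

This order is attained. Index the coordinates by $s\in\{-1,1\}^k$ and let $W_s=\delta\sum_{i\le k}s_i\epsilon_i$, with independent random signs $\epsilon_i$. Then $\E\max(W)=\delta k$ and $\E\max(Z)=\sqrt{2/\pi}\,\delta k$.

\section{Application to Bootstrap Approximation}\label{sec:boot}

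In practice $\Sigma$ is unknown, and critical values are obtained by simulation. Let $e_1,\dots,e_n$ be i.i.d.\ standard normal variables independent of $\xi=\{\xi_i\}_{i=1}^n$. The Gaussian wild bootstrap version of $W$ is $W^\circ=\sum_{i=1}^ne_i\xi_i$.

\begin{theorem}\label{thm:boot}
Suppose that $\Sigma$ has unit diagonal, $M_\infty\le\delta$ and $n\ge3$. Fix $y\in\R^d$ and set $T=\max(W-y)$, $T^\circ=\max(W^\circ-y)$ and $\Delta_n=\delta(L\log n)^{3/2}$. With probability at least $1-1/n$,
\[
\sup_{t\in\R}|\P(T^\circ\le t\mid\xi)-\P(T\le t)|\le C\Delta_n .
\]
Moreover, for $\alpha\in(0,1)$, the critical value $t^\circ_\alpha=\inf\{t:\P(T^\circ>t\mid\xi)\le\alpha\}$ satisfies
\[
|\P(T>t_\alpha^\circ)-\alpha|\le C\Delta_n .
\]
\end{theorem}

\begin{remark}
Applied to $(W,-W)$, the theorem covers $T=\|W\|_\infty$. For $\delta=B/\sqrt n$ the bound is $n^{-1/2}$ up to logarithms. The usual argument compares the two Gaussian laws through the square root of the largest entry of the covariance error, and so gives $n^{-1/4}$. We show instead that the bootstrap distribution function is concentrated around its mean.
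\end{remark}

\section{Proofs}\label{sec:proofs}

For symmetric matrices we write $A[x]=x^\top Ax$ and $\ip{A}{A'}=\tr(AA')$, and $A\preceq A'$ means that $A'-A$ is positive semidefinite. We put $\nabla^3f[x,x,z]=\sum_{j,k,l}x_jx_kz_l\,\partial_{jkl}f$ and
\[
\rho=\sup_{y\in\R^d}|\P(W\le y)-\P(Z\le y)|.
\]
The standard normal density on $\R$ is denoted by $\phi$. We will often use Nazarov's inequality (\citealp{Na03}; \citealp[Lemma A.1]{CCK17}): if all coordinates of a Gaussian vector $Z'$ in $\R^d$ have variance at least $1/2$, then
\begin{equation}\label{eq:naz}
\P(0<\max(Z'-y)\le t)\le Ct\sqrt L\qquad(y\in\R^d,\ t>0).
\end{equation}

\subsection{Basic estimate}

\begin{lemma}\label{lem:stein}
Suppose that $M_\infty\le\delta$. Let $f\in C^3(\R^d)$, and let $A$ be a continuous function with values in the positive semidefinite matrices such that
\[
|\nabla^3f(w)[x,x,z]|\le\|z\|_\infty A(w)[x],\qquad A(w')\preceq C_1A(w)\ \text{ if }\|w'-w\|_\infty\le\delta .
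\]
Then, for $0<s\le1$, $y\in\R^d$ and $Y=sW-y$,
\[
\big|\E\ip{\Sigma}{\Hess f(Y)}-s^{-1}\E[W\cdot\nabla f(Y)]\big|\le2C_1^2\delta\,\E\ip{\Sigma}{A(Y)}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_i=\Var(\xi_i)$ and $Y^{(i)}=Y-s\xi_i$. Let $\xi_i'$ be a copy of $\xi_i$ and $U$ a uniform variable on $[0,1]$, independent of each other and of $\xi$. Then
\begin{align*}
\E\ip{\Sigma_i}{\Hess f(Y)}&=\E\Hess f(Y^{(i)}+s\xi_i)[\xi_i'],\\
s^{-1}\E[\xi_i\cdot\nabla f(Y)]&=\E\Hess f(Y^{(i)}+Us\xi_i)[\xi_i].
\end{align*}
By the assumptions and independence, each right-hand side differs from $\E\ip{\Sigma_i}{\Hess f(Y^{(i)})}$ by at most
$C_1\delta\,\E\ip{\Sigma_i}{A(Y^{(i)})}\le C_1^2\delta\,\E\ip{\Sigma_i}{A(Y)}$. Now sum over $i$.
\end{proof}

\subsection{Smoothing}

Fix $\beta>0$ and $\eps\ge2/\beta$, and define
\[
F(w)=\frac1\beta\log\sum_{j=1}^de^{\beta w_j},\qquad \sigma(t)=\frac1{1+e^{-t}},\qquad h(w)=\sigma(F(w)/\eps).
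\]
Since $0\le F(w)-\max(w)\le L/\beta$, for $\eta\in(0,1)$ and $a\ge L/\beta+\eps\log(1/\eta)$ we have
\begin{equation}\label{eq:sand}
h(w-a)-\eta\le1_{\{\max(w)>0\}}\le h(w+a)+\eta .
\end{equation}
The function $t\mapsto(1+t^{1/(\beta\eps)})^{-1}$ is completely monotone, equals $1$ at $0$ and vanishes at infinity. It is therefore the Laplace transform of a positive random variable $\Theta$. Let $\zeta_j=\beta^{-1}\log(E_j/\Theta)$, where the $E_j$ are i.i.d.\ standard exponential variables independent of $\Theta$. Then
\begin{equation}\label{eq:mix}
1-h(w)=\E\exp\Big(-\Theta\sum_je^{\beta w_j}\Big)=\P(w\le\zeta).
\end{equation}
We always take $\zeta$ independent of the other variables.

For $u\in[0,1]$ let $h_u(w)=\E h(w+\sqrt uZ)$, so that $\partial_uh_u=\frac12\ip{\Sigma}{\Hess h_u}$. Suppressing $u$, put
\[
p_j=\partial_jh_u>0,\qquad p=\sum_jp_j\le\frac1{4\eps},\qquad \ell_j=\log(\eps p_j)<0,
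\]
\[
\cI=\sum_jp_j\nabla\ell_j\nabla\ell_j^\top,\qquad \cJ=-\sum_jp_j\Hess\ell_j,\qquad \cQ=\cI+\cJ .
\]
Note that
\begin{equation}\label{eq:hessp}
\Hess p_j=p_j(\nabla\ell_j\nabla\ell_j^\top+\Hess\ell_j),\qquad \Hess p=\cI-\cJ .
\end{equation}

\begin{lemma}\label{lem:Q}
The following hold for every covariance matrix $\Sigma$ and every $u\in[0,1]$.
\begin{enumerate}
\item[(a)] $\|\nabla\ell_j\|_1\le3\beta$, $\ 0\le-\Hess\ell_j[x]\le2\beta^2\|x\|_\infty^2$ and $\cJ[x]\le2\beta^2\sum_kp_kx_k^2$.
\item[(b)] $|\nabla^3h_u[x,x,z]|\le\|z\|_\infty\cQ[x]$.
\item[(c)] $\cQ(w')\preceq C\cQ(w)$ whenever $\|w'-w\|_\infty\le1/\beta$.
\item[(d)] $|\one\cdot\nabla\ell_j|\le1/\eps$. If $\Sigma$ has unit diagonal, then $\ip{\Sigma}{\cQ}\le4\ip{\Sigma}{\cI}+2p/\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi=\nabla F$, a probability vector, and let $\Var_\pi(x)=\sum_k\pi_k(x_k-\pi\cdot x)^2$. We have $\eps\partial_jh=\sigma'(F/\eps)\pi_j=e^{-V_j}$, where
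\[
V_j(w)=\chi(F(w))-\beta w_j,\qquad \chi(t)=\beta t-\log\sigma'(t/\eps).
\]
Here $|\chi'-\beta|\le1/\eps\le\beta/2$ and $0<\chi''(t)=2\eps^{-2}\sigma'(t/\eps)\le\eps^{-2}$. Also
\begin{equation}\label{eq:HV}
\Hess V_j[x]=\beta\chi'(F)\Var_\pi(x)+\chi''(F)(\pi\cdot x)^2 .
\end{equation}
Hence $V_j$ is convex, and
\begin{equation}\label{eq:Vb}
\|\nabla V_j\|_1\le3\beta,\quad |\one\cdot\nabla V_j|\le\frac1\eps,\quad \Hess V_j[\one]\le\frac1{\eps^2},\quad \Hess V_j[x]\le2\beta^2\sum_k\pi_kx_k^2 .
\end{equation}

Fix $j$ and $w$, and let $S=(u\Sigma)^{1/2}$. Let $\mu_w$ be the probability measure on $\R^d$ with density proportional to $e^{-U}$, where $U(z)=V_j(w+Sz)+|z|^2/2$. With the derivatives of $V_j$ evaluated at $w+Sz$, differentiation gives
\[
-\nabla\ell_j(w)=\int\nabla V_j\,d\mu_w,\qquad
-\Hess\ell_j(w)[x]=\int\Hess V_j[x]\,d\mu_w-\Var_{\mu_w}(x\cdot\nabla V_j).
\]
Let $\mathcal L=\Delta-\nabla U\cdot\nabla$. The functions $\mathcal L\varphi$, $\varphi\in C_c^\infty$, are dense among the mean-zero functions in $L^2(\mu_w)$. Indeed, a function $k$ orthogonal to all of them is smooth by elliptic regularity and satisfies $\mathcal Lk=0$. Then $\int|\nabla(\theta k)|^2d\mu_w=\int k^2|\nabla\theta|^2d\mu_w$ for every cutoff function $\theta$, so $k$ is constant. Consequently, for smooth bounded $f$,
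\[
\Var_{\mu_w}(f)=\sup_{\varphi\in C_c^\infty}\int\{2\nabla f\cdot\nabla\varphi-(\mathcal L\varphi)^2\}\,d\mu_w .
\]
Integration by parts gives $\int(\mathcal L\varphi)^2d\mu_w=\int\{\|\Hess\varphi\|_{H.S.}^2+\Hess U[\nabla\varphi]\}d\mu_w$. Taking $f=x\cdot\nabla V_j$ and completing the square, we obtain
\begin{equation}\label{eq:var}
-\Hess\ell_j(w)[x]=\inf_{\varphi\in C_c^\infty}\int\Big\{\Hess V_j[x-S\nabla\varphi]+|\nabla\varphi|^2+\|\Hess\varphi\|_{H.S.}^2\Big\}d\mu_w .
\end{equation}
In particular, $0\preceq-\Hess\ell_j\preceq\int\Hess V_j\,d\mu_w$. Together with \eqref{eq:Vb}, this proves the first two claims of (a), the first claim of (d), and $-\Hess\ell_j[\one]\le\eps^{-2}$. Since $\pi_k\sum_j\partial_jh=\partial_kh$, it also gives
\[
\cJ(w)[x]\le\sum_j\E\big\{(\partial_jh\,\Hess V_j[x])(w+\sqrt uZ)\big\}\le2\beta^2\sum_kp_k(w)x_k^2 .
\]
This completes (a). Part (b) follows from $\nabla^3h_u[x,x,z]=\sum_jz_j\Hess p_j[x]$, \eqref{eq:hessp} and the concavity of $\ell_j$.

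For (c), suppose the argument of $V_j$ is moved by at most $1/\beta$ in the maximum norm, and let $\pi'$ be the new value of $\pi$. Then $\pi'_k\le e^2\pi_k$, so that
\[
\Var_{\pi'}(x)+(\pi'\cdot x-\pi\cdot x)^2=\sum_k\pi'_k(x_k-\pi\cdot x)^2\le e^2\Var_\pi(x).
\]
Moreover, $\chi'(F)$ and $\chi''(F)$ change by bounded factors, and $\chi''\le\beta\chi'$. By \eqref{eq:HV}, $\Hess V_j(w'+Sz)\preceq C\Hess V_j(w+Sz)$ for all $z$. By \eqref{eq:Vb}, $d\mu_{w'}/d\mu_w\le e^6$. Every term in \eqref{eq:var} is nonnegative, so
\[
-\Hess\ell_j(w')\preceq-C\Hess\ell_j(w).
\]
The same holds along the segment from $w$ to $w'$, where also $-\Hess\ell_j[w'-w]\le2$ by (a). The Cauchy--Schwarz inequality now gives
\[
|x\cdot\nabla\ell_j(w')-x\cdot\nabla\ell_j(w)|^2\le-C\Hess\ell_j(w)[x].
\]
Finally $p_j(w')\le e^3p_j(w)$, and (c) follows.

For the second claim of (d), let $s_j$ be the $j$th column of $\Sigma$. Then $s_js_j^\top\preceq\Sigma$ because $\Sigma_{jj}=1$. By the symmetry of third derivatives, $\ip{\Sigma}{\Hess p}=\sum_js_j^\top(\Hess p_j)\one$. Therefore
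\[
|\ip{\Sigma}{\cI-\cJ}|\le\sum_j\frac{p_j}{\eps}\Big(\Sigma[\nabla\ell_j]^{1/2}+\ip{\Sigma}{-\Hess\ell_j}^{1/2}\Big)\le\frac12\ip{\Sigma}{\cI+\cJ}+\frac p{\eps^2}.
\]
This gives $\ip{\Sigma}{\cJ}\le3\ip{\Sigma}{\cI}+2p/\eps^2$, as required.
\end{proof}

\subsection{A trace bound}

\begin{lemma}\label{lem:trace}
Let $0<u\le1$ and let $\Sigma$ have unit diagonal. Let $Y$ be a random vector such that $\P(0<\max(Y-y)\le t)\le\kappa_1t+\kappa_2$ for all $y\in\R^d$ and $t>0$. Then
\begin{equation}\label{eq:trace}
\E\ip{\Sigma}{\cQ(Y)}\le C\big(\kappa_1Lu^{-1}+\kappa_2L^{3/2}u^{-3/2}\big).
\end{equation}
If we assume only that $\Sigma_{jj}\ge1/2$ for all $j$, then $\ip{\Sigma}{\cQ(w)}\le CL^{3/2}u^{-3/2}$ for all $w$.
\end{lemma}

\begin{proof}
Since $\cQ$ is bounded and depends continuously on $\Sigma$, we may assume that $\Sigma$ is invertible. Let $\Phi_\Sigma(b)=\P(Z\le b)$, $f_j=\partial_j\Phi_\Sigma$ and $f_{jk}=\partial_{jk}\Phi_\Sigma$. By \eqref{eq:mix}, $p_j(w)=u^{-1/2}\E f_j(b)$ with $b=(\zeta-w)/\sqrt u$. The $j$th term of $\ip{\Sigma}{\cQ(w)}$ is nonnegative, and by \eqref{eq:hessp} and the Cauchy--Schwarz inequality it equals
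\begin{equation}\label{eq:jterm}
\frac{2\Sigma[\nabla p_j]}{p_j}-\ip{\Sigma}{\Hess p_j}\le u^{-3/2}\,\E\Big[\frac{2\Sigma[\nabla f_j(b)]}{f_j(b)}-\ip{\Sigma}{\Hess f_j(b)}\Big].
\end{equation}
Put $T_1=\sum_j\Sigma[\nabla f_j]/f_j$, $T_2=-\sum_j\ip{\Sigma}{\Hess f_j}$ and $\kappa=\kappa_1\sqrt u$. The random vector $b=(\zeta-Y)/\sqrt u$ satisfies
\begin{equation}\label{eq:bac}
\P(0<\max(z-b)\le t)\le\kappa t+\kappa_2\qquad(z\in\R^d,\ t>0).
\end{equation}
For \eqref{eq:trace}, it suffices to bound $\E T_1(b)$ and $\E T_2(b)$ from above by $C(\kappa L+\kappa_2L^{3/2})$.

First fix $b$. Write $Z_j=\nu_j\cdot G$, where $G\sim N(0,I_d)$ and the $\nu_j$ are linearly independent unit vectors, and let $\cK=\{x:\nu_j\cdot x\le b_j\text{ for all }j\}$. The $j$th facet of $\cK$ is $b_j\nu_j+\cK_j$ with $\cK_j\subset\nu_j^\perp$. The intersection of the $j$th and $k$th facets is $c_{jk}+\cK_{jk}$, with $c_{jk}\in\operatorname{span}(\nu_j,\nu_k)$ and $\cK_{jk}\subset\{\nu_j,\nu_k\}^\perp$. Let $\omega_j$ and $\omega_{jk}$ be the standard Gaussian measures of $\cK_j$ and $\cK_{jk}$ in these subspaces, and let $\theta_{jk}\in(0,\pi)$ be the angle between $\nu_j$ and $\nu_k$. Then
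\[
f_j=\phi(b_j)\omega_j,\qquad f_{jk}=\frac{\gamma_{jk}}{\sin\theta_{jk}},\quad\text{where }\gamma_{jk}=\frac{e^{-|c_{jk}|^2/2}}{2\pi}\,\omega_{jk}\quad(j\ne k).
\]

\emph{Step 1: the term $T_1$.} Translating $\cK$ by $x$ replaces $b$ by $(b_k+\nu_k\cdot x)_k$. Differentiating in $x$ shows that $\Sigma[\nabla\log f_j]=b_j^2+|m_j|^2$, where $m_j$ is the Gaussian barycenter of $\cK_j$. Jensen's inequality gives $e^{|m_j|^2}\le e^{|m_j|^2/2}/\omega_j$. Hence $\Sigma[\nabla\log f_j]\le2\log(1/f_j)$.

Let $b_*=\min_jb_j$. Every boundary point of $\cK$ has norm at least $|b_*|$, and a convex set at distance $t$ from the origin has Gaussian measure at most $e^{-t^2/2}$. Thus $f_j\le e^{-b_*^2/2}$. Using $x\log(1/x)\le2x\log d+\sqrt x/d$, we get
\begin{equation}\label{eq:T1}
T_1\le4L\sum_jf_j+2e^{-b_*^2/4}.
\end{equation}

\emph{Step 2: the term $T_2$.} Translation along $\nu_j$ gives $\sum_k\Sigma_{jk}\partial_kf_j=-b_jf_j$. It follows that
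\[
\ip{\Sigma}{\Hess\Phi_\Sigma}=-\sum_jb_jf_j,\qquad \one\cdot\nabla f_j=-b_jf_j+\sum_{k\ne j}(1-\Sigma_{jk})f_{jk}.
\]
Applying $\one\cdot\nabla$ to the first identity and using the second, we find
\[
T_2=\sum_j(1-b_j^2)f_j+\sum_{j<k}(b_j+b_k)\tan(\theta_{jk}/2)\,\gamma_{jk}.
\]
Since $b_j+b_k=(\nu_j+\nu_k)\cdot c_{jk}\le2\cos(\theta_{jk}/2)|c_{jk}|$,
\begin{equation}\label{eq:T2}
T_2\le\sum_jf_j+\sum_{j<k}|c_{jk}|\,\theta_{jk}\gamma_{jk}.
\end{equation}
The singular factors $1/\sin\theta_{jk}$ have disappeared.

\emph{Step 3: outer normal regions.} Let $r_j=\sqrt L+|b_j|$ and $r_{jk}=\sqrt L+|c_{jk}|$. With relative interiors, define
\begin{align*}
N_j&=b_j\nu_j+\operatorname{int}\cK_j+\{t\nu_j:0<t\le1/r_j\},\\
N_{jk}&=c_{jk}+\operatorname{int}\cK_{jk}+\{z\in\operatorname{cone}(\nu_j,\nu_k):0<|z|\le1/r_{jk}\}.
\end{align*}
These sets are disjoint, because the nearest-point projection onto $\cK$ maps each into the relative interior of the corresponding face. The last set in the definition of $N_{jk}$ is a sector of area $\theta_{jk}/(2r_{jk}^2)$, on which $|c_{jk}+z|^2\le|c_{jk}|^2+3$. Arguing in the same way for $N_j$, we have
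\[
f_j\le Cr_j\P(G\in N_j),\qquad |c_{jk}|\theta_{jk}\gamma_{jk}\le Cr_{jk}^3\P(G\in N_{jk}).
\]
Let $P_{jk}$ be the orthogonal projection onto $\operatorname{span}(\nu_j,\nu_k)$, with $j=k$ allowed, and put $R=1+\sqrt L+\max_{j,k}|P_{jk}G|$. Then $\E R^4\le CL^2$. If $G\in N_{jk}$, then $R\ge r_{jk}$ and $0<\max(Z-b)\le1/r_{jk}$, and similarly for $N_j$. Grouping the faces by the size of $r_j$ or $r_{jk}$, we obtain
\[
\sum_jf_j\le C\sum_rr\,\Pi_r(b),\qquad \sum_{j<k}|c_{jk}|\theta_{jk}\gamma_{jk}\le C\sum_rr^3\,\Pi_r(b),
\]
where $r$ runs over $\sqrt L,2\sqrt L,4\sqrt L,\dots$ and $\Pi_r(b)=\P(R\ge r,\ 0<\max(Z-b)\le1/r)$.

Now let $b$ be random, as in \eqref{eq:bac}, and independent of $G$. Conditioning on $G$ gives $\E\Pi_r(b)\le CL^2r^{-4}(\kappa/r+\kappa_2)$. Hence
\[
\E\sum_jf_j\le C(\kappa+\kappa_2\sqrt L),\qquad \E\sum_{j<k}|c_{jk}|\theta_{jk}\gamma_{jk}\le C(\kappa L+\kappa_2L^{3/2}).
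\]
Also $\E e^{-b_*^2/4}\le C(\kappa+\kappa_2)$, by \eqref{eq:bac} applied to unit intervals. With \eqref{eq:T1} and \eqref{eq:T2}, this proves \eqref{eq:trace}.

For the last claim, define $f_j$ from the correlation matrix of $Z$ and put $b_j=(\zeta_j-w_j)/\sqrt{u\Sigma_{jj}}$. Then \eqref{eq:jterm} holds with the correlation matrix on the right and with the left-hand side multiplied by $\Sigma_{jj}^{1/2}\ge2^{-1/2}$. That side is nonnegative, so we may sum over $j$ and use the bounds above with $\kappa=0$ and $\kappa_2=1$.
\end{proof}

\subsection{An entropic correction}

Let $\tau_0=1/(6\beta)$, $|\tau|\le\tau_0$ and $\ell=(\ell_1,\dots,\ell_d)^\top$. By Lemma \ref{lem:Q}(a), $\tau\ell$ is $\frac12$-Lipschitz in the maximum norm. Hence the equation
\begin{equation}\label{eq:v}
v+\tau\ell(v)=w
\end{equation}
has a unique solution $v=v(u,\tau,w)$. It is smooth in all variables and $2$-Lipschitz in $w$ for the maximum norm. Define
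\[
g_{u,\tau}(w)=h_u(v)+\tau p(v).
\]

\begin{lemma}\label{lem:g}
Write $g=g_{u,\tau}$.
\begin{enumerate}
\item[(a)] $\nabla g(w)=\nabla h_u(v)$, $\ \partial_ug(w)=\frac12\ip{\Sigma}{\Hess h_u(v)}$ and $\partial_\tau g(w)=\sum_jp_j(v)(1-\ell_j(v))$.
\item[(b)] If $\tau\ne0$, then $\tau^{-1}\{\Hess h_u(v)-\Hess g(w)\}\succeq\frac23\cI(v)$.
\item[(c)] $|\nabla^3g(w)[x,x,z]|\le8\|z\|_\infty\cQ(v)[x]$.
\item[(d)] $\eps p(v)\le e^2\{g(w+\eps)-g(w)\}$. If $\eta\in(0,1)$ and $a\ge\tau_0\log(d/\eta)$, then
\begin{equation}\label{eq:gsand}
h_u(w-a)-\eta\le g_{u,-\tau_0}(w)\le h_u(w)\le g_{u,\tau_0}(w)\le h_u(w+a)+\eta .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
All of $p_j,\ell_j,\cI,\cJ,\cQ$ are evaluated at $v$. Taking total differentials, we have $dp=\sum_jp_j\,d\ell_j$ and, by \eqref{eq:v}, $dv+\tau\,d\ell=dw-\ell\,d\tau$. Therefore
\[
dg=(\partial_uh_u)(v)\,du+\sum_jp_j\,dw_j+\sum_jp_j(1-\ell_j)\,d\tau ,
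\]
which is (a).

Let $D=\operatorname{diag}(p_j)$ and let $N$ be the Jacobian matrix of $\ell$. Then $DN=\Hess h_u$ is symmetric, so $N$ is self-adjoint on $\R^d$ with the weights $p_j$. The matrix $\tau N$ has norm at most $1/2$ on $\ell^\infty$, and hence also on the weighted spaces $\ell^1$ and $\ell^2$. By (a) and \eqref{eq:v}, $\Hess g=DN(I_d+\tau N)^{-1}$. Thus
\[
\Hess h_u(v)-\Hess g(w)=\tau DN(I_d+\tau N)^{-1}N .
\]
The spectrum of $(I_d+\tau N)^{-1}$ lies in $[2/3,2]$ and $\cI[x]=\sum_jp_j(Nx)_j^2$, so (b) follows.

For (c), replace $w$ by $w+tx$, let $\lambda(t)=\ell(v)$, and use primes for derivatives in $t$. From \eqref{eq:v},
\[
v'=x-\tau\lambda',\qquad \lambda'=(I_d+\tau N)^{-1}Nx,\qquad \lambda''=(I_d+\tau N)^{-1}\big(\Hess\ell_j[v']\big)_{j\le d}.
\]
Hence $\sum_jp_j\lambda_j'^2\le4\cI[x]$. By Lemma \ref{lem:Q}(a),
\[
\sum_jp_j|\lambda_j''|\le2\cJ[v']\le4\cJ[x]+4\tau^2\cJ[\lambda']\le4\cJ[x]+32\tau^2\beta^2\cI[x]\le4\cQ[x].
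\]
Since $\partial_jg=\eps^{-1}e^{\lambda_j}$, we have $\nabla^3g[x,x,z]=\sum_jz_jp_j(\lambda_j'^2+\lambda_j'')$, and (c) follows.

For $x=\one$, Lemma \ref{lem:Q}(d) gives $\|\lambda'\|_\infty\le2/\eps$. So $\one\cdot\nabla g(w+t)\ge e^{-2}\,\one\cdot\nabla g(w)=e^{-2}p$ for $0\le t\le\eps$, which proves the first claim of (d). Next, let $\Lambda=\log(d/\eta)$. The inequality $x(1-\log x)\le\Lambda x+e^{-\Lambda}$ with $x=\eps p_j$ yields
\[
0\le\partial_\tau g\le\Lambda\,\one\cdot\nabla g+\eta/\eps .
\]
Thus $g_{u,\tau}(w)$ is nondecreasing in $\tau$, while $g_{u,\tau}(w-\tau\Lambda)-\tau\eta/\eps$ is nonincreasing. As $g_{u,0}=h_u$ and $\tau_0\le\eps$, we obtain \eqref{eq:gsand}.
\end{proof}

Now suppose that $M_\infty\le\delta$, and take $\beta=c_1/\delta$ with $c_1\le1/2$. For $y\in\R^d$ put
\[
Y_u=\sqrt{1-u}\,W-y,\qquad g_u^\pm=g_{u,\pm\tau_0}.
\]
By Lemmas \ref{lem:g}(c) and \ref{lem:Q}(c), Lemma \ref{lem:stein} applies to $g_u^\pm$ with $A(w)=8\cQ(v)$. For $u<1$,
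\[
\frac d{du}\E g_u^\pm(Y_u)=\frac12\E\ip{\Sigma}{\Hess h_u(v)}-\frac{\E[W\cdot\nabla g_u^\pm(Y_u)]}{2\sqrt{1-u}},
\]
where $v=v(u,\pm\tau_0,Y_u)$. Add and subtract $\frac12\E\ip{\Sigma}{\Hess g_u^\pm(Y_u)}$, and use Lemmas \ref{lem:g}(b) and \ref{lem:stein}. Since $\tau_0=\delta/(6c_1)$, we get
\begin{equation}\label{eq:drift}
\pm\frac d{du}\E g_u^\pm(Y_u)\ge\frac{\delta}{18c_1}\E\ip{\Sigma}{\cI(v)}-C_2\delta\,\E\ip{\Sigma}{\cQ(v)},
\end{equation}
where the absolute constant $C_2$ does not depend on $c_1$. We fix $c_1\le1/2$ so that $1/(18c_1)\ge4C_2$.

\subsection{Proof of Theorem \ref{thm:main}}

It suffices to prove \eqref{eq:main} with $\rho$ in place of $\rho_{\mathcal R}$. Indeed, applying that bound to $(W,-W)$ handles closed bounded rectangles, and the others follow by taking limits.

\emph{Step 1: $q=\infty$.} Let $M_\infty\le\delta$ and $\eta=\delta L^{3/2}$. Let $K\ge2/c_1$ be an absolute constant to be chosen; the constants $C$ below do not depend on it. We may assume that $\eta\le1/(2K)$, as otherwise $\rho\le1\le2K\Psi(\eta)$. Set
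\[
\beta=c_1/\delta,\qquad \eps=K\delta L,\qquad u_0=K^2\eta^2,\qquad a=2\eps\log(1/\eta).
\]
Then $\eps\ge2L/\beta$ and $u_0\le1/4$, and $a$ is admissible in both \eqref{eq:sand} and \eqref{eq:gsand}. Also $a\sqrt L=2K\Psi(\eta)$ and $\delta u_0/\eps^3=1/K$. By \eqref{eq:naz} and the definition of $\rho$, for $u\le1/2$,
\begin{equation}\label{eq:ac}
\P(0<\max(Y_u-z)\le t)\le Ct\sqrt L+2\rho\qquad(z\in\R^d,\ t>0).
\end{equation}

Consider first $u\ge u_0$. Apply Lemma \ref{lem:stein} to $h_u$ with $A=\cQ$. Then apply Lemma \ref{lem:trace}, using \eqref{eq:ac} for $u\le1/2$ and $(\kappa_1,\kappa_2)=(0,1)$ for $u>1/2$. This gives
\[
\Big|\frac d{du}\E h_u(Y_u)\Big|\le C\delta\,\E\ip{\Sigma}{\cQ(Y_u)}\le C\eta\big(u^{-1}+\rho u^{-3/2}\big).
\]
Integrating from $u_0$ to $1$, we obtain
\begin{equation}\label{eq:large}
|\E h_{u_0}(Y_{u_0})-\E h(Z-y)|\le C\mathcal E,\qquad\text{where }\mathcal E=\Psi(\eta)+\rho/K .
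\end{equation}

Next consider $u\le u_0$. By \eqref{eq:drift} and Lemma \ref{lem:Q}(d),
\[
\pm\frac d{du}\E g_u^\pm(Y_u)\ge-C\delta\eps^{-2}\,\E p(v).
\]
Take $Z$ independent of $W$. Lemma \ref{lem:g}(d), \eqref{eq:mix} and \eqref{eq:ac} give
\begin{align*}
\eps\,\E p(v)&\le C\,\E\{h_u(Y_u+a+\eps)-h_u(Y_u-a)\}+C\eta\\
&=C\,\P\big(-a-\eps<\max(Y_u+\sqrt uZ-\zeta)\le a\big)+C\eta\le C\{K\Psi(\eta)+\rho\}.
\end{align*}
Integrating from $0$ to $u_0$ and using $\delta u_0/\eps^3=1/K$, we obtain
\begin{equation}\label{eq:small}
\E g_0^+(Y_0)\le\E g_{u_0}^+(Y_{u_0})+C\mathcal E,\qquad \E g_0^-(Y_0)\ge\E g_{u_0}^-(Y_{u_0})-C\mathcal E .
\end{equation}

The bounds \eqref{eq:large} and \eqref{eq:small} hold for every $y$. Combining them with \eqref{eq:sand} and \eqref{eq:gsand}, we find
\begin{align*}
\P(\max(W-y)>0)&\le\E g_0^+(Y_0+a)+\eta\le\E g_{u_0}^+(Y_{u_0}+a)+C\mathcal E\\
&\le\E h_{u_0}(Y_{u_0}+2a)+C\mathcal E\le\E h(Z-y+2a)+C\mathcal E\\
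&\le\P(\max(Z-y)>-3a)+C\mathcal E .
\end{align*}
The same chain with $g^-$ gives $\P(\max(W-y)>0)\ge\P(\max(Z-y)>3a)-C\mathcal E$. By \eqref{eq:naz},
\[
\rho\le CK\Psi(\eta)+C\rho/K .
\]
Choosing $K$ large enough proves $\rho\le C\Psi(\eta)$.

\emph{Step 2: $q<\infty$.} Put $\delta=L^{-1/q}M_q$ and $\eta=\delta L^{3/2}$. We may assume that $\eta\le1/3$. Let $B_i=\{\|\xi_i\|_\infty>\delta\}$, let $\nu$ be the number of the $B_i$ that occur, and let
\[
\Delta=\sum_i\E[\|\xi_i\|_\infty^21_{B_i}]\le\delta^{2-q}M_q^q=\eta^2/L^2 .
\]
Note that $\E[\delta^2\nu]\le\Delta$. Let $\cF$ be generated by the vectors $\xi_i1_{B_i}$, and put $\mu_i=\E[\xi_i\mid\cF]$ and $\mu=\sum_i\mu_i$. The $\mu_i$ are independent and centered. On $B_i$ we have $\mu_i=\xi_i$. On $B_i^c$, $\mu_i$ is a constant $m_i$ with $\|m_i\|_\infty\le\delta$ and $\P(B_i^c)\|m_i\|_\infty\le\E[\|\xi_i\|_\infty1_{B_i}]$. Hence $\sum_i\E\|\mu_i\|_\infty^2\le2\Delta$. Symmetrization and the sub-Gaussian maximal inequality give $\E\|\mu\|_\infty\le C\sqrt{L\Delta}$.

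Let $\Gamma_i=\Var(\xi_i\mid B_i^c)$, with $\Gamma_i=0$ if $\P(B_i^c)=0$. Given $\cF$, the vectors $\xi_i-\mu_i$ are independent, centered and bounded by $2\delta$ in the maximum norm, and their sum has covariance $\Sigma_\cF=\sum_i1_{B_i^c}\Gamma_i$. Let $\Gamma=\sum_i\Gamma_i$. The three matrices
\[
\Gamma-\Sigma_\cF,\qquad \Gamma-\E\Sigma_\cF,\qquad \Sigma-\E\Sigma_\cF=\Var(\mu)
\]
are positive semidefinite, with diagonal entries at most $\delta^2\nu$, $\Delta$ and $2\Delta$, respectively. The event $\{\delta^2\nu\le1/4\}$ has probability at least $1-4\Delta$. On it, the diagonal entries of $\Sigma_\cF$, $\Gamma$ and $\E\Sigma_\cF$ are at least $1/2$.

By \eqref{eq:naz}, adding an independent vector $X$ to a Gaussian vector with such variances changes its distribution function by at most $C\sqrt L\,\E\|X\|_\infty$. We apply Step 1 conditionally on $\cF$, after standardizing the coordinates. We then remove the shift $\mu$ and pass from $\Sigma_\cF$ to $\Sigma$ through $\Gamma$ and $\E\Sigma_\cF$. On the above event this gives
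\[
|\P(W\le y\mid\cF)-\P(Z\le y)|\le C\big\{\Psi(\eta)+\sqrt L\,\|\mu\|_\infty+L\delta\sqrt\nu+L\sqrt\Delta\big\}.
\]
Taking expectations, $\rho\le C\{\Psi(\eta)+L\sqrt\Delta+\Delta\}\le C\Psi(\eta)$. \qed

\subsection{Proof of Theorem \ref{thm:mean}}

Let $\delta=M_\infty\in(0,\infty)$. Repeat the construction with $h=F$ and $\ell_j=\log p_j$. Then $\partial_jh=e^{-V_j}$ with $\chi(t)=\beta t$. The proofs of Lemma \ref{lem:Q}(a)--(c), Lemma \ref{lem:g}(a)--(c) and \eqref{eq:drift} apply without change, and none of them uses the diagonal of $\Sigma$.

Now $p\equiv1$, so $\cQ=2\cI$ by \eqref{eq:hessp}. By \eqref{eq:drift}, $\E g_u^+(Y_u)$ is nondecreasing and $\E g_u^-(Y_u)$ is nonincreasing on $[0,1]$. Moreover, $\partial_\tau g=1-\sum_jp_j\log p_j\in[0,L]$. Hence
\[
\E F(W-y)\le\E g_0^+(Y_0)\le g_1^+(-y)\le\E F(Z-y)+\tau_0L ,
\]
and likewise $\E F(W-y)\ge\E F(Z-y)-\tau_0L$. Since $0\le F-\max\le L/\beta$ and $\beta=c_1/\delta$, the theorem follows. \qed

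\subsection{Proof of Proposition \ref{prop:lower}}

Let $k=\lfloor\log_4d\rfloor$, so that $k\le L\le4k$, and let $\delta=x/(2L^{3/2})$. We use $4^k$ coordinates, indexed by $j\le2^k$ and $s\in\{-1,1\}^k$, and repeat one of them to reach dimension $d$. With independent random signs $\epsilon_i$ and $\epsilon'_{ij}$, let
\[
W_{j,s}=\delta\sum_{i=1}^ks_i\epsilon_i+\sqrt{\frac{1-k\delta^2}{m}}\sum_{i=1}^m\epsilon'_{ij}.
\]
This is a sum of $n=k+m$ independent vectors, and its coordinates have unit variance. We have $M_q\le\delta k^{1/q}+m^{1/q-1/2}$, so $L^{3/2-1/q}M_q\le x$ for large $m$.

Let $G_j$ and $G_i'$ be independent standard normal variables, and put
\[
X=\sqrt{1-k\delta^2}\,\max_{j\le2^k}G_j,\qquad Y=\delta\sum_{i=1}^k(1-|G_i'|).
\]
As $m\to\infty$, $\max(W)-\delta k$ converges in law to $X$, while $\max(Z)-\delta k$ has the law of $X-Y$. We have $\E Y\ge\delta k/5$ and $\E Y^2\le\delta^2k^2\le1/k$. The classical variance bound for a maximum of independent normal variables gives $\Var(X)\le C/k$. By Chebyshev's inequality, there is an interval of length $C/\sqrt k$ that contains both $X$ and $X-Y$ with probability at least $0.99$. If $\varphi$ is the nearest-point projection onto this interval, then
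\[
\E\varphi(X)-\E\varphi(X-Y)\ge\E Y-\tfrac1{10}(\E Y^2)^{1/2}\ge\delta k/10 .
\]
The left-hand side is at most $Ck^{-1/2}\sup_t|\P(X\le t)-\P(X-Y\le t)|$. Hence $\rho_{\mathcal R}\ge c\delta k^{3/2}\ge cx$ for large $m$. \qed

\subsection{Proof of Theorem \ref{thm:boot}}

We may assume that $\Delta_n$ is smaller than a suitable absolute constant. Note that $n\delta^2\ge1$. Take $\beta=1/(4\delta)$, $\eps=2/\beta$ and $a=L/\beta+\eps\log n$, so that $a\sqrt L\le C\Delta_n$. Define
\[
H_t=\E[h(W^\circ-y-t)\mid\xi].
\]
Apply Theorem \ref{thm:main} to the vectors $e_i\xi_i$ with $q=2\log n$, for which $M_q\le C\delta\sqrt{\log n}$. Together with \eqref{eq:sand} for $\eta=1/n$ and \eqref{eq:naz}, this gives
\begin{equation}\label{eq:Hmean}
|\E H_t-\P(\max(Z-y)>t)|\le C\Delta_n .
\end{equation}

We next bound the fluctuations of $H_t$. Let $D_i$ be $H_t$ minus its value when $\xi_i$ is replaced by $0$. Fix $\xi$, and define $p_j,\ell_j,p,\cQ$ at $w=-y-t$ with $u=1$ and with $\widehat\Sigma=\sum_i\xi_i\xi_i^\top$ in place of $\Sigma$. For a fixed $i$, let $\varphi(x)$ and $\varphi_j(x)$ be the expectations of $h(W^\circ+w)$ and $\partial_jh(W^\circ+w)$ given $e_i=x$. Then $\varphi''=\sum_j\xi_{ij}\varphi_j'$. By Lemma \ref{lem:Q}(a) for the covariance $\widehat\Sigma-\xi_i\xi_i^\top$, the function $\lambda_j=\log\varphi_j$ satisfies $0\le-\lambda_j''\le1/8$.

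Let $\mu_j$ be the probability measure with density $\varphi_j\phi/p_j$. Since $\lambda_j$ is concave, the inequality of \citet{BL76} gives $\Var_{\mu_j}(\lambda_j')\le\int\lambda_j''^2\,d\mu_j\le\frac18\int|\lambda_j''|\,d\mu_j$. Therefore
\[
\xi_i\cdot\nabla\ell_j=\int\lambda_j'\,d\mu_j,\qquad
-\Hess\ell_j[\xi_i]=\int|\lambda_j''|\,d\mu_j-\Var_{\mu_j}(\lambda_j')\ge\Var_{\mu_j}(\lambda_j'),
\]
and so $\sum_jp_j\int\lambda_j'^2\,d\mu_j\le\cQ[\xi_i]$. Taylor's formula gives $D_i=\int\varphi''(x)\,\E(e_i-|x|)_+\,dx$, and $\E(e_i-|x|)_+\le\phi(x)$. Hence
\[
|D_i|\le\delta\sum_jp_j\int|\lambda_j'|\,d\mu_j\le\delta\sqrt{p\,\cQ[\xi_i]},\qquad\text{and so}\qquad
\sum_iD_i^2\le\delta^2p\,\ip{\widehat\Sigma}{\cQ}.
\]
If $\min_j\widehat\Sigma_{jj}\ge1/2$, then $p\le C\sqrt L$ by \eqref{eq:mix} and \eqref{eq:naz}, and Lemma \ref{lem:trace} yields $\sum_iD_i^2\le C\delta^2L^2$. In any case $\sum_iD_i^2\le n$. Since $\sum_i\E\xi_{ij}^4\le\delta^2$, the Chernoff bound for the lower tail of a sum of nonnegative variables gives $\P(\min_j\widehat\Sigma_{jj}<1/2)\le de^{-1/(8\delta^2)}$. With $r=3\log n$, this is at most $n^{-r}$ because $\Delta_n$ is small. Thus $\|(\sum_iD_i^2)^{1/2}\|_{L^r}\le C\delta L$.

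Let $\cF_i$ be generated by $\xi_1,\dots,\xi_i$. The martingale differences of $H_t$ are $\E[D_i\mid\cF_i]-\E[D_i\mid\cF_{i-1}]$. We use Burkholder's square function inequality, whose constant is at most $r$, and the dual Doob inequality $\|\sum_i\E[X_i\mid\cF_i]\|_{L^s}\le s\|\sum_iX_i\|_{L^s}$ for $X_i\ge0$ and $s\ge1$. They give
\[
\|H_t-\E H_t\|_{L^r}\le Cr^{3/2}\delta L\le C\Delta_n .
\]
By Markov's inequality, $|H_t-\E H_t|\le C\Delta_n$ except with probability $n^{-3}$.

Let $t_1,\dots,t_{n-1}$ be the quantiles of $\max(Z-y)$ at the levels $1/n,\dots,(n-1)/n$. With probability at least $1-1/n$, the last bound holds at all the points $t_k\pm a$. By \eqref{eq:sand},
\[
H_{t+a}-1/n\le\P(T^\circ>t\mid\xi)\le H_{t-a}+1/n .
\]
On this event, \eqref{eq:Hmean} and \eqref{eq:naz} show that $|\P(T^\circ\le t\mid\xi)-\P(\max(Z-y)\le t)|\le C\Delta_n$ at every $t_k$, and hence at every $t$ by monotonicity. In particular, $t_\alpha^\circ$ lies between the quantiles of $\max(Z-y)$ at the levels $1-\alpha\pm C\Delta_n$, interpreted as $\pm\infty$ for levels outside $(0,1)$. Both claims now follow, since $\rho\le C\Delta_n$ by Theorem \ref{thm:main}. \qed

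\end{document}
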